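\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\jj}{\mathcal{J}}
\newcommand{\rr}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{A stable family whose Julia sets do not move holomorphically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a stable family of rational maps the Julia set moves holomorphically, and the motion conjugates the dynamics. For endomorphisms of $\pp^k$, Berteloot, Bianchi and Dupont proved that stability yields a holomorphic motion of almost every point of the small Julia set. It has remained open whether the whole of this set moves. We show that it need not. For all $k\geq 2$ and $d\geq 2$ we give a stable family of endomorphisms of $\pp^k$ of degree $d$ whose Julia sets move holomorphically over no open set of parameters, and in which no two maps are topologically conjugate on their Julia sets.
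\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $(f_t)_{t\in\Lambda}$ be a holomorphic family of endomorphisms of $\pp^k$ of degree $d\geq 2$. The \emph{Julia set} $J_t$ is the support of the equilibrium measure of $f_t$. It is totally invariant, and the repelling cycles that it contains are dense in it \cite{briend-duval}. We say that $J_t$ \emph{moves holomorphically} over a domain $V\subset \Lambda$ if
$$\set{(t,x)\ :\ t\in V,\ x\in J_t}$$
is a union of pairwise disjoint holomorphic graphs over $V$. We ask neither that the graphs depend continuously on the point, nor that they be compatible with the dynamics.

When $k=1$, Ma\~n\'e, Sad and Sullivan \cite{mss} and Lyubich \cite{lyubich} proved that if the repelling cycles can be followed holomorphically, then $J_t$ moves holomorphically and the maps $f_t|_{J_t}$ are topologically conjugate. The proof rests on the $\lambda$-lemma, which fails for general subsets of $\cc^k$.

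\medskip

The stability theory for $k\geq 2$ is due to Berteloot, Bianchi and Dupont \cite{bbd}. A family is \emph{stable} if the sum of the Lyapunov exponents of the equilibrium measure is a pluriharmonic function of $t$. For $k=2$ and $\Lambda$ simply connected, \cite[Thm 1.1]{bbd} asserts that stability is equivalent to each of the following properties:
\begin{itemize}
\item[-] the repelling cycles in $J_t$ can be followed holomorphically over $\Lambda$, as repelling cycles in $J_t$;
\item[-] a subset of $J_t$ of full equilibrium measure moves holomorphically, in a way compatible with the dynamics (there is an \emph{equilibrium lamination});
\item[-] there is no \emph{Misiurewicz parameter}: if a repelling periodic point of $J_{t_0}$ belongs to $f_{t_0}^n(\mathrm{Crit}(f_{t_0}))$, then its continuation belongs to $f_{t}^n(\mathrm{Crit}(f_{t}))$ for all $t$ near $t_0$.
\end{itemize}
The characterizations of stability were extended to arbitrary families in any dimension by Berteloot and Buff \cite{bb} and by Bianchi, Ji and Xie \cite{bjx}.

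In a stable family every point of $J_{t_0}$ lies on the graph of a holomorphic map $\gamma$ such that $\gamma(t)\in J_t$ for all $t$. Such maps are provided by the support of the \emph{equilibrium web} \cite[Lemma 2.5]{bbd}. Their graphs could cross, however, so this is only a branched motion. Thus the main conclusion of the one-dimensional theory has been left open:
\begin{quote}
\emph{In a stable family, does the Julia set move holomorphically? Are nearby maps at least topologically conjugate on their Julia sets?}
\end{quote}
The possibility of branching is discussed in the introductions of \cite{br, bjx}. The same question for the weakly stable families of H\'enon maps of Dujardin and Lyubich \cite{dl} is studied by Berger and Dujardin in \cite{berger-dujardin}.

The results obtained so far are on the positive side. Bianchi and Rakhimov \cite{br} proved that the motion is well defined almost everywhere for every ergodic measure on the Julia set which has positive Lyapunov exponents and does not charge the post-critical set. Astorg and Bianchi \cite{ab} proved that a stable family of polynomial skew products containing one hyperbolic map consists of hyperbolic maps, so the answer is positive for such families. To our knowledge, no stable family was known in which branching actually occurs.

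\medskip

We prove that the answer to both questions is negative, in every dimension $k\geq 2$ and every degree. For $k=2$ the examples are polynomial skew products over a fixed base.

\subsection{Setting and main result}
Fix $d\geq 2$ and $\lambda=e^{2\pi i\theta}$, where $\theta$ is a Brjuno number. The polynomial
$$q(w)=\lambda w+w^d$$
has a Siegel disk $\Delta$ centered at $0$. Its other fixed points have multiplier $d-(d-1)\lambda$, so they are repelling. We denote by $J(q)$ and $K(q)$ its Julia set and filled Julia set.

Fix $v\in\Delta\setminus\set{0}$. If $d=2$ we also require that $v-1\notin K(q)$. This is possible because in that case $q(-1)=1-\lambda$ is a repelling fixed point, so that $-1\in\partial K(q)$.

Given a large real number $M$, put $R=M^{3d}$ and
\begin{equation}\label{eq:family}
f_t(z,w)=\big(z+R(z-z^d),\ q(w)-(tz)^{d-1}(w-v)\big),\qquad t\in \Lambda=D\Big(M,\frac{M}{4d}\Big).
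\end{equation}
The homogeneous part of degree $d$ vanishes only at the origin, so $f_t$ extends to an endomorphism of $\pp^2$ of degree $d$.

\begin{thm}\label{thm:main}
If $M$ is large enough, the family \eqref{eq:family} has the following properties.
\begin{itemize}
\item[(i)] It is stable, and $t\mapsto J_t$ is continuous for the Hausdorff topology.
\item[(ii)] $J_t$ does not move holomorphically over any disk $V\subset\Lambda$.
\item[(iii)] If $t,\tilde t\in\Lambda$ are distinct, then $f_t|_{J_t}$ and $f_{\tilde t}|_{J_{\tilde t}}$ are not topologically conjugate.
\end{itemize}
\end{thm}

Since the graphs in the support of the equilibrium web fill the Julia sets, assertion (ii) gives at once:

\begin{cor}
The parameters over which two distinct graphs in the support of the equilibrium web of \eqref{eq:family} intersect are dense in $\Lambda$.
\end{cor}

Taking products, we obtain the result in all dimensions.

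\begin{cor}\label{cor:higher}
For all $k\geq 2$ and $d\geq 2$ there is a holomorphic family of endomorphisms of $\pp^k$ of degree $d$, parameterized by a disk, which satisfies \emph{(i)}, \emph{(ii)} and \emph{(iii)}.
\end{cor}

The mechanism comes from Dujardin's construction of a non-laminar Green current \cite{dujardin}. In a skew product with a Siegel disk, the rotation spreads local structure along entire invariant circles, and a continuum must meet every invariant circle that separates two of its points. In \cite{dujardin} the Siegel disk is in the base, and these two facts produce intersections which rule out a lamination in dynamical space. We put the Siegel disk in a fiber and rule out a lamination in $\Lambda\times\pp^2$. A piece $E_t$ of $J_t$ lies in the unstable set of $\set{0}\times\Delta$, and the backward orbit of each point of $E_t$ forces a whole invariant circle into $J_t$. As $t$ varies these circles run into each other. No bifurcation occurs, because the critical orbits stay away from them.

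Several other ingredients have precedents. Skew products over a Cantor set with a prescribed polynomial in a fixed fiber were used by Jonsson \cite{jonsson} and by DeMarco and Hruska \cite{dh}. Sumi \cite[Remark 3.3]{sumi} observed that fiberwise Julia sets can accumulate at the center of a Siegel disk. The use of the harmonicity of the logarithm of a radius under a holomorphic motion is familiar from the study of Siegel disks, where it goes back to Sullivan (see \cite{bp}). The invariant behind (iii) is a modulus of stability in the sense of Palis \cite{palis}.

\medskip

Theorem \ref{thm:main} is proved in \S\ref{sec:proofs}. In \S\ref{sec:further} we deduce Corollary \ref{cor:higher} and indicate what the examples leave open.

\section{Proof of the main theorem}\label{sec:proofs}

\subsection{Basic properties of the examples}
We let $t$ vary in the larger disk $\Lambda'=D(M,M/2)$. The symbols $O(\cdot)$ and $o(\cdot)$ always refer to $M\to\infty$, with $d,\lambda,v$ fixed. They are uniform in everything else, including $t$, numbers of iterates and choices of inverse branches. We write $\dd_r=D(0,r)$ and $L=\set{0}\times\cc$. The line $L$ is invariant, and $f_t$ acts on it as $q$.

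The boundary of $\Delta$ lies in the closure of the critical orbits of $q$, while an orbit in the Fatou set accumulates on at most finitely many points of $J(q)$. So some critical point belongs to $J(q)$. The rotations of order dividing $d-1$ commute with $q$ and permute its critical points transitively. Hence \emph{all critical orbits of $q$ lie in $J(q)$}. In particular $K(q)$ and $J(q)$ are connected. Note also that $\abs{q(w)}>\abs{w}$ for $\abs{w}>2$, and $K(q)\subset\overline{\dd}_2$.

Let $B:\cc\setminus K(q)\to\cc\setminus\overline\dd$ be the B\"ottcher coordinate with $B(w)=w+O(1)$ at infinity. Let $G$ be the Green function, equal to $\log\abs{B}$ outside $K(q)$. Let $\phi:\Delta\to\dd$ be a biholomorphism such that $\phi\circ q=\lambda\phi$. Fix $\delta>0$ and $\rho<1$ such that $\overline D(v,3\delta)\subset\phi^{-1}(\dd_\rho)\setminus\set{0}$ and, if $d=2$, $\overline D(v-1,3\delta)\cap K(q)=\emptyset$.

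\medskip

Put $p(z)=z+R(z-z^d)$. Its set of fixed points is $Z=\set{e\in\cc:e^d=e}$. For large $M$, the set $p^{-1}(\dd_2)$ has $d$ components $U_e$, $e\in Z$, and $U_e$ lies within $O(1/R)$ of $e$. The inverse branches $\dd_2\to U_e$ have derivative bounded by $2/R$. We denote by $s:\dd_2\to U_0$ the branch fixing $0$, and put $U_*=\bigcup_{e\neq 0}U_e$. The points with bounded orbit under $p$ form a Cantor set $J(p)\subset U_0\cup U_*$. The orbit of every point of $J(p)\setminus\set{0}$ meets $U_*$.

Omitting $t$ from the notation, we write $f_t(z,w)=(p(z),q_z(w))$ and $f_t^n(z,w)=(p^n(z),q_z^n(w))$. Let $K_t\supset J_t$ be the set of points with bounded orbit. For $z\in J(p)$, its fiber $K_{t,z}\subset\cc$ has logarithmic capacity $1$, since the $q_z$ are monic, and
\begin{equation}\label{eq:jonsson}
J_t=\overline{\bigcup\nolimits_{z\in J(p)}\set{z}\times\partial K_{t,z}}
\end{equation}
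(see \cite[\S\S 2 and 4]{jonsson}). In particular $\set{0}\times J(q)\subset J_t$, and
\begin{equation}\label{eq:spread}
\text{for all } z\in J(p),\ w\in\cc, \text{ there exists } (z,w')\in J_t \text{ with } \abs{w'-w}\geq 1.
\end{equation}
For $z\in U_0\cup U_*$ we have $\abs{tz}\leq 1.6M$, so
\begin{equation}\label{eq:escape}
\abs{q_z(w)}\geq 2\abs{w}\quad\text{whenever}\quad\abs{w}\geq 2M.
\end{equation}
Therefore $K_t\subset J(p)\times\dd_{2M}$. The first lemma locates $K_t$ more precisely.

\begin{lem}\label{lem:position}
For $z\in U_*$, the polynomial $q_z$ has $d$ inverse branches $\beta_e$, $e\in Z$, on $\dd_{3M}$. They depend holomorphically on $t$ and satisfy
\begin{equation}\label{eq:beta}
\beta_e=et+O(1),\qquad \beta_e'=c_e\,t^{1-d}(1+o(1)),\qquad \beta_0(y)=v-t^{1-d}y+o(1),
\end{equation}
where $c_0=-1$ and $c_e=1/(d-1)$ for $e\neq 0$.

Let $(z,w)\in K_t$. If $z\in U_0$ then $w=O(M^{1/2})$. If $z\in U_*$, one of the following holds:
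\begin{itemize}
\item[(a)] $w=v+o(1)$;
\item[(b)] $d=2$ and $w=v-1+o(1)$;
\item[(c)] $w=et+O(1)$ for some $e\in Z\setminus\set{0}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $z\in U_*$ and $y\in\dd_{3M}$. Since $z^{d-1}=1+O(1/R)$, the coefficients of the monic polynomial $u\mapsto t^{-d}(q_z(tu)-y)$ differ from those of $u^d-u$ by $O(1/M)$. So it has one simple root within $O(1/M)$ of each $e\in Z$. This defines $\beta_e(y)$ and gives the first estimate. The second follows from $q_z'(w)=\lambda+dw^{d-1}-(tz)^{d-1}$. The third follows from $(tz)^{d-1}(w-v)=q(w)-y$, where $w=\beta_0(y)=O(1)$.

Now let $(z,w)\in K_t$ and $y=q_z(w)$, so that $w,y\in\dd_{2M}$. If $z\in U_0$, then $q(w)=y+o(1)$, whence $w=O(M^{1/2})$. If $z\in U_*$, then $w=\beta_e(y)$ for some $e$, and $e\neq 0$ gives (c). In all cases $w/t$ is within $o(1)$ of $Z$. The same is then true of $y/t$, since $(p(z),y)\in K_t$. So for $e=0$ the third estimate gives (a) or (b).
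\end{proof}

We call the alternative that holds, together with the value of $e$ in case (c), the \emph{type} of $(z,w)$. Different types correspond to regions at a positive distance from each other. Hence the type is a locally constant function of $(t,z,w)$.

Over $U_0$ the fiber maps follow $q$, however long the orbit stays there.

\begin{lem}\label{lem:shadow}
Let $m\geq 0$ and $z\in s^m(\dd_2)$. If $q^m(w)$ or $q^m_z(w)$ belongs to $\dd_{3M}$, then
$$\abs{q_z^j(w)-q^j(w)}\leq 1/M\quad\text{for }0\leq j\leq m.$$
\end{lem}

\begin{proof}
Put $\vartheta=2M^d/R$, so that $2M\sum_{i\geq 1}\vartheta^i\leq 1/M$. For $\zeta\in U_0$ we have
\begin{equation}\label{eq:lip}
\vert q_\zeta'\vert\leq M^d\quad\text{and}\quad\abs{q_\zeta-q}\leq M^{d+1}\abs{\zeta}\quad\text{on }\dd_{4M}.
\end{equation}
By \eqref{eq:escape}, one of the two orbits stays in $\dd_{3M}$ up to time $m$. Let $a_j$ be the distance between them at time $j$. As long as $j<m$ and $a_j\leq 1$, we get
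$$a_{j+1}\leq M^da_j+2M^{d+1}(2/R)^{m-j}.$$
Since $a_0=0$, by induction $a_j\leq 2M\sum_{i<j}M^{d(j-i)}(2/R)^{m-i}\leq 2M\sum_{i<j}\vartheta^{m-i}\leq 1/M$.
\end{proof}

\begin{prop}\label{prop:critical}
The only critical points of $f_t$ in $K_t$ are the points $(0,c)$ with $q'(c)=0$.
\end{prop}

\begin{proof}
The Jacobian of $f_t$ is $p'(z)q_z'(w)$, and $p'\neq 0$ on $J(p)$. Let $(z,w)\in K_t$ with $z\neq 0$. If $z\in U_*$, then $q_z'(w)\neq 0$ by Lemma \ref{lem:position}. Otherwise let $m\geq 1$ be the first integer such that $p^m(z)\in U_*$. By Lemmas \ref{lem:position} and \ref{lem:shadow}, the disk $D(q^m(w),2\delta)$ is contained in $\dd_{3M}\setminus J(q)$. It therefore carries an inverse branch $h$ of $q^m$ sending its center to $w$. By Lemma \ref{lem:shadow}, $\abs{q_z^m\circ h-\mathrm{id}}\leq 1/M$. The Cauchy estimate gives $(q_z^m)'(w)\neq 0$, hence $q_z'(w)\neq 0$.
\end{proof}

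It follows that \emph{if $z\neq 0$ is periodic under $p$, then $K_{t,z}$ is a Cantor set}. Indeed it is the filled Julia set of a polynomial all of whose critical points escape.

\subsection{Proof of Theorem \ref{thm:main}} The proof has four steps.

\medskip

\noindent\emph{Step 1: stability.} Suppose that a repelling periodic point $x\in J_{t_0}$ is the image under $f_{t_0}^n$ of a critical point. By Proposition \ref{prop:critical}, this critical point is $(0,c)$ with $q'(c)=0$. It is critical for every $t$, and its orbit does not depend on $t$. By the implicit function theorem the continuation of $x$ is constant, so it remains in $f_t^n(\mathrm{Crit}(f_t))$. Thus there is no Misiurewicz parameter, and the family is stable over $\Lambda'$.

Let $\jj$ be the set of holomorphic maps $\gamma:\Lambda'\to\cc^2$ such that $\gamma(t)\in J_t$ for all $t$. As recalled in the introduction, $J_t=\set{\gamma(t):\gamma\in\jj}$ for every $t$. Since $\jj$ is uniformly bounded, it is equicontinuous, so $J_t$ varies continuously. This proves (i).

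Since $J(p)$ is totally disconnected, every $\gamma\in\jj$ has the form $\gamma(t)=(z,w(t))$ with $z$ constant. If $z\in U_*$, the type of $\gamma(t)$ does not depend on $t$.

\medskip

\noindent\emph{Step 2: the Julia set inside the Siegel disk.} We first extend the linearizing coordinate to the unstable set of the Siegel disk.

\begin{lem}\label{lem:chart}
There exist an open set $N_t\supset\dd_2\times D(v,2\delta)$ and a function $\xi_t$ on $N_t$, holomorphic in $(t,z,w)$, with the following properties:
\begin{itemize}
\item[-] $(z,\xi_t):N_t\to\dd_2\times\dd_\rho$ is a biholomorphism, and $\xi_t(0,w)=\phi(w)$;
\item[-] in this chart, $f_t$ is given over $U_0$ by $(z,\xi)\mapsto(p(z),\lambda\xi)$;
\item[-] $\xi_t(z,w)=\phi(w)+o(1)$ on $\dd_2\times D(v,2\delta)$.
\end{itemize}
\end{lem}

\begin{proof}
For $(z,w)\in\dd_2\times\Delta$ put $\Phi_m(z,w)=q^m_{s^m(z)}\big((q|_\Delta)^{-m}(w)\big)$. By Lemma \ref{lem:shadow}, the orbits involved stay in $\dd_3$. So \eqref{eq:lip} gives
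$$\abs{\Phi_{m+1}-\Phi_m}\leq M^{dm}\cdot 2M^{d+1}(2/R)^{m+1}=2M\vartheta^{m+1}.$$
Hence $\Phi_m$ converges uniformly to a function $\Phi$, holomorphic in $(t,z,w)$. It satisfies $\abs{\Phi-w}\leq 1/M$, $\Phi(0,w)=w$ and
$$q_{s(z)}\big(\Phi(s(z),w)\big)=\Phi(z,q(w)).$$
By the Cauchy estimates, $\partial_w\Phi=1+o(1)$ on a fixed neighborhood of $\phi^{-1}(\overline\dd_\rho)$. Two points with the same image under $\Phi(z,\cdot)$ are at most $2/M$ apart, so $\Phi(z,\cdot)$ is injective on $\phi^{-1}(\dd_\rho)$. By Rouch\'e's theorem the image of this domain contains $D(v,2\delta)$. The required chart is the inverse of $(z,\xi)\mapsto(z,\Phi(z,\phi^{-1}(\xi)))$.
\end{proof}

Let $g_t:N_t\to N_t$ be the inverse branch of $f_t$ given in the chart by $(z,\xi)\mapsto(s(z),\lambda^{-1}\xi)$. Let $E_t\subset N_t$ be the set of points of $J_t\cap(U_*\times\cc)$ of type (a). It is compact. It is also non-empty: if $z_1\in U_1$ is the point with $p(z_1)=0$, then by \eqref{eq:beta}, $E_t$ contains $(z_1,\beta_0(y))$ for every $(0,y)\in J_t$. Put
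$$\rr_t=\set{\abs{\xi_t(x)}:x\in E_t},\qquad X_t=J_t\cap(\set{0}\times\Delta).$$
The compact set $\rr_t$ lies within $o(1)$ of $\abs{\phi(v)}\in(0,\rho)$.

\begin{lem}\label{lem:circles}
$X_t=\set{(0,w):w\in\Delta,\ \abs{\phi(w)}\in\rr_t}$.
\end{lem}

\begin{proof}
If $x\in E_t$, the points $g_t^n(x)$ belong to $J_t$. Since $\theta$ is irrational, they accumulate on the whole invariant circle of $L$ where $\abs{\phi}=\abs{\xi_t(x)}$. This proves one inclusion.

Conversely, let $(0,w)\in X_t$. Since $w\notin J(q)$, by \eqref{eq:jonsson} it is a limit of points $y_j=(\zeta_j,w_j)\in J_t$ with $\zeta_j\neq 0$ and $w_j\in\Delta$. Let $m_j$ be the first integer such that $p^{m_j}(\zeta_j)\in U_*$, and let $x_j=f_t^{m_j}(y_j)$. By Lemma \ref{lem:shadow}, the second coordinate of $x_j$ is within $1/M$ of $q^{m_j}(w_j)\in\Delta$. So $x_j$ is of type (a), that is, $x_j\in E_t$. Moreover $\abs{\phi(w_j)}=\abs{\phi(q^{m_j}(w_j))}=\abs{\phi(v)}+o(1)$. It follows that $(0,w)\in N_t$, so $y_j\in N_t$ for large $j$. By Lemma \ref{lem:chart}, $\abs{\xi_t(y_j)}=\abs{\xi_t(x_j)}\in\rr_t$. We conclude by letting $j\to\infty$.
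\end{proof}

\medskip

\noindent\emph{Step 3: absence of holomorphic motion.} We follow the outermost circle of $X_t$, whose radius is $r(t)=\max\rr_t$. A holomorphic motion would force a single element of $\jj$ to realize this maximum on an open set of parameters. We exclude this with two lemmas.

\begin{lem}\label{lem:extreme}
If $x\in E_t$ and $\abs{\xi_t(x)}=r(t)$, then the orbit of $x$ does not meet $L$.
\end{lem}

\begin{proof}
Write $x=(z,w)$ and $r=r(t)$, and suppose that $f_t^n(x)=(0,y)$, with $n$ minimal. By Proposition \ref{prop:critical}, $f_t^n$ is a local biholomorphism at $x$. The function $\psi=\xi_t\circ f_t^{-n}$ is holomorphic near $(0,y)$, with $\partial_w\psi\neq 0$ and $\abs{\psi(0,y)}=r$. The points of $J_t$ near $x$ belong to $E_t$, so
\begin{equation}\label{eq:max}
\abs{\psi}\leq r\quad\text{on $J_t$, near }(0,y).
\end{equation}

By Proposition \ref{prop:critical} again, $q_z^n$ has no critical value in the full continuum $K(q)$. Its inverse branch $\iota$ sending $y$ to $w$ thus extends to a neighborhood of $K(q)$. The connected set $\set{z}\times\iota(K(q))\subset K_t$ is of type (a), and $\set{z}\times\iota(J(q))\subset E_t$. Apply the maximum principle to the univalent function $\psi(0,\cdot)=\xi_t(z,\iota(\cdot))$. We find that $y\in J(q)$ and that $\abs{\psi(0,\cdot)}\leq r$ on $K(q)$.

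Let $\mathbf n$ be the unit vector in the direction of the gradient of $\abs{\psi(0,\cdot)}$ at $y$. There is $c>0$ such that for all small $\e>0$,
\begin{equation}\label{eq:outside}
\abs{\psi(0,\cdot)}\geq r+c\e\quad\text{on }D_\e=D(y+\e\mathbf n,\e/2).
\end{equation}
In particular $G(y+\e\mathbf n)>0$. We will find points of $J_t$ very close to $\set{0}\times D_\e$.

Fix $(1,b)\in J_t$ with $b=t+O(1)$, obtained by applying $\beta_1$ to any point of $J_t$ in the fixed fiber $z=1$. Then $G(b)=\log M+O(1)$. For large $m$, choose $\e_m\to 0$ such that $y_m=y+\e_m\mathbf n$ satisfies $G(y_m)=d^{-m}G(b)$. When $d^{-m}G(b)<\pi$, the map
$$F(\omega)=B^{-1}\big(B(y_m)\exp(d^{-m}\omega)\big),\qquad\abs{\omega}<G(b),$$
is univalent, sends $0$ to $y_m$ and omits $y$. Since $G(b)$ is large, the Koebe theorems give $F(\dd_4)\subset D_{\e_m}$. As $\vert B(y_m)^{d^m}\vert=\abs{B(b)}$, the function $\log\big(B/B(y_m)^{d^m}\big)$ has a branch on $D(b,2)$ of modulus at most $\pi+o(1)<4$. Composing it with $F$ gives an inverse branch $h:D(b,2)\to D_{\e_m}$ of $q^m$.

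By Lemma \ref{lem:shadow} and Rouch\'e's theorem, $q^m_{s^m(1)}\circ h$ takes the value $b$. We obtain $w_m\in h(D(b,2))$ such that $(s^m(1),w_m)\in J_t$. Comparing \eqref{eq:max} and \eqref{eq:outside} yields
$$\e_m\leq C\abs{s^m(1)}\leq C(2/R)^m,$$
with $C$ independent of $m$. On the other hand, the $q$-orbits of $w_m$ and $y$ stay in $\dd_{3M}$ up to time $m$, so
$$1\leq\abs{q^m(w_m)-q^m(y)}\leq 2M^{dm}\e_m.$$
Since $R>2M^d$, these inequalities are incompatible for large $m$.
\end{proof}

The next lemma says that each inverse branch of the first return map to $U_*\times\cc$ contracts more strongly as $\abs{t}$ increases, by an amount independent of the return time.

\begin{lem}\label{lem:pullback}
Let $(z,w(t))$ be an element of $\jj$ with $z\in U_*$. Assume that $z$ first returns to $U_*$ at time $n\geq 1$, and put $\hat w(t)=q_z^n(w(t))$. Let $\e$ be a holomorphic function on $\Lambda'$ with $\abs{\e}\leq M^{-1/3}$. Then there is a holomorphic function $\kappa$ on $\Lambda'$, with $0<\abs{\kappa}\leq 1$, such that
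$$q_z^n(w+\kappa\e)=\hat w+\e\ \text{ on }\Lambda'\qquad\text{and}\qquad\re\frac{t\kappa'(t)}{\kappa(t)}\leq-\frac12\ \text{ on }\Lambda.$$
\end{lem}

\begin{proof}
Put $m=n-1$, $Q=q^m_{p(z)}$, $w_1=q_z(w)$ and $u=q^m(w_1)$. By Lemma \ref{lem:shadow}, $\abs{u-\hat w}\leq 1/M$. Let $\Omega$ be $D(v,3\delta)$, $D(v-1,3\delta)$ or $D(eM,3M/4)$, according to the type of $(p^n(z),\hat w)$. This disk lies in $\dd_{2M}\setminus J(q)$ and contains $D(u(t),2\delta)$ for every $t$. As $\Lambda'$ is connected, there is an inverse branch $h$ of $q^m$ on $\Omega$, \emph{independent of $t$}, such that $w_1=h\circ u$.

We have $\abs{Q\circ h-\mathrm{id}}\leq 1/M$ on $\Omega$. So there is a unique $u^+(t)\in D(u(t),\delta)$ with $Q(h(u^+))=\hat w+\e$. It is holomorphic in $t$, and $u^+-u=(1+o(1))\e$. By the Koebe distortion theorem, $h(u^+)-w_1=(1+o(1))h'(u)\e$. We now apply the branch $\beta_{e'}$ of $q_z^{-1}$ which sends $w_1$ to $w$. By \eqref{eq:beta}, $\beta_{e'}(h(u^+))=w+\kappa\e$, where $\kappa$ is a product of three holomorphic difference quotients and
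\begin{equation}\label{eq:kappa}
\kappa(t)=c_{e'}\,t^{1-d}\,h'(u(t))\,(1+o(1)).
\end{equation}
Since $\abs{h(y)}\leq\max(2,\abs{y})$, the Cauchy estimate in $\Omega$ gives $h'(u)=O(1)$. Hence $0<\abs{\kappa}\leq 1$.

We claim that
\begin{equation}\label{eq:hprime}
h'(u(t))=A\,t^{-\sigma}(1+o(1))\quad\text{on }\Lambda',
\end{equation}
where $A\neq 0$ and $\sigma\geq 0$ do not depend on $t$. For types (a) and (b), $u(t)$ is within $o(1)$ of the center of $\Omega$. So \eqref{eq:hprime} holds with $\sigma=0$, by the distortion theorem.

For type (c), put $\chi=B\circ h$ and $\Psi=B^{-1}$. Then $\chi^{d^m}=B$, so
$$h'=d^{-m}\,(\Psi'\circ\chi)\,\chi\,B'/B.$$
Now $B(u(t))=et(1+o(1))$ and $B'(u(t))=1+o(1)$. Thus at $u(t)$, the factor $\chi B'/B$ is a constant multiple of $t^{d^{-m}-1}(1+o(1))$. To handle the factor $\Psi'\circ\chi$ we use the bound
$$\abs{\frac{\zeta\Psi''(\zeta)}{\Psi'(\zeta)}}\leq\frac{C}{\log\abs{\zeta}}\quad\text{for }\abs{\zeta}>1,$$
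where $C$ depends only on $q$. It follows from the Koebe theorem near the unit circle, and from the Laurent expansion of $\Psi$ near infinity. As $t$ ranges over $\Lambda'$, $\log\chi(u(t))$ stays in a convex set of diameter $O(d^{-m})$ on which the real part is $d^{-m}(\log M+O(1))$. So $\log\Psi'(\chi(u(t)))$ varies by $O(1/\log M)$. This proves \eqref{eq:hprime} with $\sigma=1-d^{-m}$.

By \eqref{eq:kappa}, \eqref{eq:hprime} and the Cauchy estimate, $t\kappa'/\kappa=1-d-\sigma+o(1)$ on $\Lambda$. The lemma follows.
\end{proof}

We can now prove (ii). Assume that $J_t$ moves holomorphically over a disk $V\subset\Lambda$. Fix $t_1\in V$ and $\tau>1$ such that $t_2=\tau t_1\in V$.

The graphs of the motion have constant first coordinate. A holomorphic function $V\to K(q)$ is constant or open, so if it takes one value in $\Delta$ it takes all its values there. Therefore $X_t$ moves holomorphically over $V$. By Lemma \ref{lem:circles}, so does the plane set $Y_t=\set{\xi:\abs{\xi}\in\rr_t}$. By S\l odkowski's theorem \cite{slodkowski}, there are homeomorphisms $\eta_t$ of $\cc$, holomorphic in $t$, such that $\eta_t(Y_{t_1})=Y_t$. They preserve the unbounded component of the complement, hence also its boundary. Thus $r(t)=\abs{\eta_t(r(t_1))}$, and \emph{$\log r$ is harmonic on $V$}.

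Choose $\gamma=(z,w)\in\jj$ such that $\gamma(t_1)\in E_{t_1}$ and $\abs{\xi_{t_1}(\gamma(t_1))}=r(t_1)$. Then $\gamma(t)\in E_t$ for all $t$. The harmonic function $\log\abs{\xi_t(\gamma(t))}-\log r(t)$ is non-positive on $V$ and vanishes at $t_1$. Hence
\begin{equation}\label{eq:always}
\abs{\xi_t(\gamma(t))}=r(t)\quad\text{for all }t\in V.
\end{equation}
By Lemma \ref{lem:extreme}, the orbit of $z$ avoids $0$. So it visits $U_*$ at infinitely many times $0=n_0<n_1<\cdots$.

Fix $\ell\geq 1$ and let $n=n_\ell$. We claim that $\jj$ contains an element $(p^n(z),q_z^n(w)+\e_\ell)$ such that
\begin{equation}\label{eq:seed}
\abs{\e_\ell}\leq M^{-1/3}\ \text{ on }\Lambda'\qquad\text{and}\qquad\abs{\e_\ell(t_1)}\geq M^{-2d}.
\end{equation}
Put $j=1$ if $p^{n+1}(z)\in U_0$, and $j=2$ otherwise. By \eqref{eq:spread} there is an element of $\jj$ over $p^{n+j}(z)$ whose distance to $f_t^{n+j}(\gamma(t))$ is at least $1$ for $t=t_1$. By Lemma \ref{lem:position}, this distance is $O(M^{j/2})$ on all of $\Lambda'$. Pull this element back $j$ times along the orbit of $\gamma$, using the branches $\beta_e$. Each of them multiplies distances by a factor between $M^{-d}$ and $O(1/M)$. This proves the claim.

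Applying Lemma \ref{lem:pullback} $\ell$ times, we get an element $\gamma_\ell=(z,w+P_\ell\e_\ell)$ of $\jj$, where $0<\abs{P_\ell}\leq 1$ and $\re(tP_\ell'/P_\ell)\leq-\ell/2$ on $\Lambda$. Integrating along $[t_1,t_2]$ gives
\begin{equation}\label{eq:decay}
\abs{P_\ell(t_2)}\leq\tau^{-\ell/2}\abs{P_\ell(t_1)}.
\end{equation}
Consider the holomorphic function
$$u_\ell(t)=\frac{\xi_t(\gamma_\ell(t))}{\xi_t(\gamma(t))}-1.$$
Both $\gamma(t)$ and $\gamma_\ell(t)$ belong to $E_t$. On the segment between them, $\xi_t=\phi(v)+o(1)$ and $\partial_w\xi_t=\phi'(v)+o(1)$. So $\abs{u_\ell}$ is comparable to $\abs{P_\ell\e_\ell}$, uniformly in $\ell$ and $t$. By \eqref{eq:always}, $\abs{1+u_\ell}\leq 1$ on $V$, so $\re u_\ell\leq 0$ there. The Schwarz lemma for maps into a half-plane gives $\abs{u_\ell(t_1)}\leq C\abs{u_\ell(t_2)}$, where $C$ depends only on $V$, $t_1$ and $t_2$. Together with \eqref{eq:seed} and \eqref{eq:decay}, this yields
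$$M^{-2d}\abs{P_\ell(t_1)}\leq C'\abs{P_\ell(t_2)}\leq C'\tau^{-\ell/2}\abs{P_\ell(t_1)},$$
with $C'$ independent of $\ell$. This is impossible for large $\ell$, and (ii) is proved.

\medskip

\noindent\emph{Step 4: absence of conjugacy.} Let $t,\tilde t\in\Lambda$. We drop the index $t$, and mark with a tilde the objects attached to $\tilde t$. Let $H:J\to\tilde J$ be a homeomorphism such that $H\circ f=\tilde f\circ H$. We must show that $t=\tilde t$.

\begin{lem}\label{lem:twist}
There exist an integer $n\geq 0$ and a continuous function $\alpha:\rr\to\cc^*$ such that $H_0=H\circ g^{n}$ maps $E$ into $\tilde N$ and
\begin{equation}\label{eq:twist}
\lambda^{n}\,\tilde\xi(H_0(x))=\alpha(\abs{\xi(x)})\,\xi(x)\quad\text{for all }x\in E.
\end{equation}
\end{lem}

\begin{proof}
Let $A$ be a connected component of $X$. By Lemma \ref{lem:circles}, it is an invariant circle or closed annulus, with no fixed point. The components of $J$ lie in vertical lines, and $X$ is open and closed in $J\cap L$. So $A$ is a component of $J$.

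Thus $H(A)$ is a non-trivial invariant component of $\tilde J$ with no fixed point. It lies in a fixed fiber. This fiber is $L$, because $\tilde K$ meets the other fixed fibers in Cantor sets. Since $J(q)$ is connected and contains a fixed point, $H(A)$ is disjoint from $\set{0}\times J(q)$. So it lies in a bounded invariant Fatou component of $q$. This component contains no critical point, so it is a Siegel disk. It equals $\Delta$, since the non-zero fixed points of $q$ are repelling.

Hence $H(X)\subset\tilde X$. In the coordinate $\phi$, the map $H|_X$ commutes with multiplication by $\lambda$, and by continuity with all rotations. So it has the form $\zeta\mapsto\alpha(\abs{\zeta})\zeta$, with $\alpha:\rr\to\cc^*$ continuous.

The sets $g^j(E)$ approach $X$ uniformly. So there is $n$ such that $H(g^j(E))\subset\tilde N\cap(U_0\times\cc)$ for all $j\geq n$. For $x\in E$, Lemma \ref{lem:chart} shows that $\lambda^j\tilde\xi(H(g^j(x)))$ does not depend on $j\geq n$. Let $j\to\infty$ along a sequence such that $\lambda^j\to 1$. Then $g^j(x)\to(0,\phi^{-1}(\xi(x)))$, and we obtain \eqref{eq:twist}.
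\end{proof}

At this stage $H$ may twist the invariant circles by different amounts. This is ruled out by the closed curves contained in $E$, which run across these circles.

\begin{lem}\label{lem:constant}
The function $\alpha$ is locally constant.
\end{lem}

\begin{proof}
Let $z_1\in U_1$ be the preimage of $0$, and $\beta_0$ the corresponding branch of $q_{z_1}^{-1}$. For $\zeta\in\dd$ put
$$x(\zeta)=\big(z_1,\beta_0(\phi^{-1}(\zeta))\big),\qquad\psi(\zeta)=\xi(x(\zeta)).$$
The function $\psi$ is univalent and close to $\phi(v)$, so it does not vanish. Fix $a\in\rr$ and let $\Gamma=\partial\dd_a$. For $\zeta\in\Gamma$ we have $x(\zeta)\in E$ and
$$\tilde f^{n+1}\big(H_0(x(\zeta))\big)=H\big(0,\phi^{-1}(\zeta)\big)=\big(0,\phi^{-1}(\alpha(a)\zeta)\big).$$
The connected set $H_0(x(\Gamma))$ lies over a single point $z'\in p^{-n-1}(0)$. By Proposition \ref{prop:critical}, the polynomial $\tilde q^{\,n+1}_{z'}$ has no critical value in $\Delta$. So one of its inverse branches $\iota$ on $\Delta$ satisfies
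$$H_0(x(\zeta))=\big(z',\iota(\phi^{-1}(\alpha(a)\zeta))\big)\quad\text{for }\zeta\in\Gamma.$$
The fiber of $\tilde N$ over $z'$ is simply connected. Hence the right-hand side belongs to $\tilde N$ for all $\zeta\in\overline\dd_a$. Put
$$\psi_{z',\iota}(\zeta)=\lambda^n\tilde\xi\big(z',\iota(\phi^{-1}(\zeta))\big),\qquad F(\zeta)=\frac{\psi_{z',\iota}(\alpha(a)\zeta)}{\psi(\zeta)}.$$
Then $F$ is holomorphic near $\overline\dd_a$, and by \eqref{eq:twist}, $F=\alpha\circ\abs{\psi}$ on $\Gamma$.

The loop $F|_\Gamma$ thus factors through the segment $\abs{\psi}(\Gamma)\subset\rr$, so it is null-homotopic within $F(\Gamma)$. By the argument principle, $F(\dd_a)\subset F(\Gamma)$. The latter set has zero area, so $F$ is a constant, which is non-zero. Taking the logarithmic derivative at $0$ gives
$$\alpha(a)\,\frac{\psi_{z',\iota}'(0)}{\psi_{z',\iota}(0)}=\frac{\psi'(0)}{\psi(0)}\neq 0.$$
So $\alpha(a)$ is determined by the pair $(z',\iota)$, for which there are finitely many possibilities. A continuous function with finitely many values is locally constant.
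\end{proof}

It remains to recover $t$ from a multiplier. Over the fixed point $z=1$, the branch $\beta_0$ is a contraction of $\dd_{3M}$ into itself. By \eqref{eq:beta}, its fixed point is $w_*=v+o(1)$, and
$$\nu(t):=q_1'(w_*)=-t^{d-1}(1+o(1))$$
is holomorphic on $\Lambda'$. Pick $(1,w_0)\in J$ with $w_0\neq w_*$, and put $x_j=(1,\beta_0^j(w_0))\in J$. Then $f(x_{j+1})=x_j$ and $x_j\to x_*=(1,w_*)$. Thus $x_*\in E$, and $x_j\in E$ for large $j$. Since $\partial_w\xi\neq 0$, the numbers $a_j=\xi(x_j)-\xi(x_*)$ satisfy
$$a_j/a_{j+1}\longrightarrow\nu(t).$$

Let $y_j=H(x_j)$ and $y_*=H(x_*)$. The point $y_*$ is fixed, and like $x_*$ it is a connected component of the Julia set. The fixed points in $\tilde J\cap L$ all lie on the continuum $\set{0}\times J(q)$, because $(0,0)\notin\tilde X$. So $y_*\notin L$.

Since $\tilde f^n\circ H_0=H$ and $L$ is invariant, Proposition \ref{prop:critical} shows that $\tilde f^n$ has a local inverse sending $y_*$ to $H_0(x_*)$. The function $\Xi=\lambda^n\tilde\xi\circ\tilde f^{-n}$ is holomorphic near $y_*$, with $\partial_w\Xi\neq 0$. By \eqref{eq:twist} and Lemma \ref{lem:constant}, for large $j$,
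\begin{equation}\label{eq:linear}
\Xi(y_j)-\Xi(y_*)=\alpha(\abs{\xi(x_*)})\,a_j.
\end{equation}
Write $y_j-y_*=(\zeta_j,b_j)$. As $\tilde f(y_{j+1})=y_j$ and $y_j\to y_*$, we have $\abs{\zeta_{j+1}}\leq(2/R)\abs{\zeta_j}$ for large $j$. Since $\abs{\nu(t)}<R/2$, it follows that $\zeta_j/a_j\to 0$. Then \eqref{eq:linear} shows that $b_j/a_j$ has a finite non-zero limit. Hence $b_j/b_{j+1}\to\nu(t)$ and $\zeta_j/b_j\to 0$. Expanding $\tilde f(y_{j+1})=y_j$ at $y_*$, we conclude that the vertical multiplier of $\tilde f$ at $y_*$ equals $\nu(t)$.

In all the fixed fibers other than $L$, $\tilde f$ acts by the same polynomial $\tilde q_1$. By \eqref{eq:beta}, the multipliers of its fixed points are $\nu(\tilde t)$ and $d-1$ numbers of the form $(d-1)\tilde t^{\,d-1}(1+o(1))$. On $\Lambda$ we have $(d-1)\abs{\arg t}<\pi/8$. So these $d-1$ numbers have positive real part, while $\re\nu(t)<0$. Therefore $\nu(t)=\nu(\tilde t)$.

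Finally, by the Cauchy estimate, $\nu'(t)=-(d-1)t^{d-2}(1+o(1))$ on $\Lambda$. This has negative real part and $\Lambda$ is convex, so $\nu$ is injective on $\Lambda$. Thus $t=\tilde t$, which proves (iii) and the theorem. \qed

\section{Further results and comments}\label{sec:further}

\subsection{Higher dimension}
We prove Corollary \ref{cor:higher} for $k\geq 3$. The map
$$F_t(z,w,y_1,\ldots,y_{k-2})=\big(f_t(z,w),y_1^d,\ldots,y_{k-2}^d\big)$$
extends to an endomorphism of $\pp^k$. Its equilibrium measure is the product of those of the factors, so its Julia set is $J_t\times\mathbb T$, where $\mathbb T=(\partial\dd)^{k-2}$. The sum of its Lyapunov exponents exceeds that of $f_t$ by $(k-2)\log d$. This gives (i).

Holomorphic maps with values in $\mathbb T$ are constant. So a holomorphic motion of $J_t\times\mathbb T$ would restrict to a motion of $J_t\times\set{y}$ for each $y\in\mathbb T$. This gives (ii).

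For (iii), let $H:J_t\times\mathbb T\to J_{\tilde t}\times\mathbb T$ be a conjugacy. The equilibrium measure of $f_t$ does not charge $L$, so the periodic points outside $L$ are dense in $J_t$. By the remark following Proposition \ref{prop:critical}, each such point $x$ is a component of $J_t$. Hence $H(\set{x}\times\mathbb T)=A\times\mathbb T$ for some component $A$ of $J_{\tilde t}$. By invariance of domain, $\mathbb T$ is not homeomorphic to a proper subset of itself, so $A$ is a point. By continuity, the first component of $H(x,y)$ is independent of $y$ for every $x\in J_t$. The same holds for $H^{-1}$. Thus $H$ induces a conjugacy between $f_t|_{J_t}$ and $f_{\tilde t}|_{J_{\tilde t}}$, and $t=\tilde t$. \qed

\subsection{The role of the neutral direction}
The circles forming $X_t$ are disjoint from the post-critical set, by Proposition \ref{prop:critical}. Each of them carries an ergodic measure with Lyapunov exponents $\log(R+1)$ and $0$. The obstruction to the motion is therefore carried by measures which fail the hypotheses of \cite{br} only by the vanishing of one exponent.

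Our family keeps a neutral multiplier constant, so it lies in a hypersurface of the space of endomorphisms. Theorem \ref{thm:main} does not decide whether the Julia set moves holomorphically over the stable open subsets of that whole space. Nor does it answer the question of \cite{berger-dujardin} for H\'enon maps.

\end{document}
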